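\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Qfc}{Q_{\mathrm{fc}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
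\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frac}{Frac}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Control of prime ideals in rational Iwasawa algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every prime ideal in the rational Iwasawa algebra of a uniform pro-$p$ group is, modulo its kernel in the group, induced from a normal subgroup with reductive Lie algebra, and we determine exactly for which groups all faithful primes are induced from the centre. This answers, in characteristic zero, a question of Konstantin Ardakov and Ken Brown.
\end{abstract}

\maketitle

\section{Introduction}

Since the work of Lazard \cite{Laz65}, the group ring of a compact $p$-adic Lie group $G$ has been studied through its completions. Given a finite extension $K$ of $\QQ_p$ with ring of integers $\OO$, these are the Iwasawa algebra $\OO G=\varprojlim \OO[G/U]$, its reduction modulo the uniformizer, and the rational Iwasawa algebra $KG=K\otimes_\OO\OO G$. They seem to have very few two-sided ideals, and \cite[Question G]{AB06} asks whether ideals can arise from anything other than closed normal subgroups and central elements. For a prime ideal $P$ one puts $P^\dagger=\{g\in G\mid g-1\in P\}$ and calls $P$ \emph{faithful} if $P^\dagger=1$. A closed subgroup $N$ \emph{controls} $P$ if $P=(P\cap KN)KG$. The expected answer, modelled on Roseblade's theorem for polycyclic groups \cite{Ros78}, is that faithful primes are controlled by the centre, apart from those which come from finite dimensional representations.

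Modulo $p$, control by the centre was proved for nilpotent groups in \cite{Ard12b} and for abelian-by-procyclic groups in \cite{Jon18}. For $KG$, Jones proved it for the primitive ideals of nilpotent groups \cite{Jon19,Jon21}, while for their prime ideals Jones and Woods \cite{JW26} obtain control by a larger subgroup. At the other extreme, Ardakov and Wadsley \cite{AW14} expected the non-zero primes of split simple groups to have finite codimension, and Mann confirmed this for certain root systems \cite{Man22,Man24}. In this paper we treat all prime ideals of $KG$ for all uniform groups $G$, with no assumption on the Lie algebra. One further source of primes turns up. We call a Lie algebra $\fg$ over $\QQ_p$ \emph{resonant} if it has a minimal ideal $\fm$, abelian and not central, and an element $X$ with $[\fg,X]$ central, such that $\fm$ and $X$ have the same centralizer in $\fg$.

\begin{theoremletter}[see Theorems \ref{thm:reductive} and \ref{thm:resonance}]\label{thm:A}
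Let $G$ be a uniform pro-$p$ group, $P$ a prime ideal of $KG$, and $\bar\fg$ the Lie algebra of $G/P^\dagger$. Then $P$ is controlled by a closed normal subgroup $D\supseteq P^\dagger$ such that the Lie algebra of $D/P^\dagger$ is a sum $\fs\oplus\fa$ of ideals of $\bar\fg$, where
\begin{itemize}
\item[(i)] $\fs$ is semisimple, and the corresponding subgroup of $G/P^\dagger$ spans a finite dimensional subalgebra of $KG/P$;
\item[(ii)] $\fa$ is abelian, and it is central in $\bar\fg$ unless $\bar\fg$ is resonant.
\end{itemize}
In particular, $\fa$ is central whenever $G$ is open in the group of $\QQ_p$-points of a linear algebraic group.
\end{theoremletter}

\begin{theoremletter}[see Corollaries \ref{cor:centre} and \ref{cor:groupring}]\label{thm:B}
Let $G$ be a uniform pro-$p$ group with Lie algebra $\fg$.
\begin{itemize}
\item[(i)] All faithful primes of $KG$ are controlled by the centre $Z(G)$ if and only if $\fg$ has no simple ideal and is not resonant.
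\item[(ii)] All non-zero ideals of $KG$ meet the group ring $K[G]$ non-trivially if and only if $\dim Z(G)\leq 1$.
\end{itemize}
\end{theoremletter}

The primes of $KG$ correspond to the primes of $\OO G$ that do not contain $p$, and we make no claim about the others.

Alekseev and Kyed \cite{AK19} study the analogue of Theorem \ref{thm:B} (ii) for group $\mathrm{C}^*$-algebras. They decompose the regular representation along a normal subgroup of finite index and cut it down by a central projection. Such projections have their Fourier coefficients on the FC-centre, and the effect of the cut is governed by the quantization of dimensions in the strong Atiyah conjecture. One step of our argument resembles this, but analyses an ideal instead of constructing one, with Goldie's theorem supplying the quantization. A prime is obtained from every open normal subgroup by cutting with a central projection. The Fourier coefficients of these projections have finite conjugacy classes, and quantization allows us to make them invertible (Proposition \ref{prop:fourier}). The remaining steps, a growth estimate for derivations and an application of Kummer theory, have no counterpart in \cite{AK19}.

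\section{Basic results on controllers}

So that we may replace $G$ by $G/P^\dagger$, we let $G$ be any quotient of a uniform group by a closed normal subgroup. For the following facts we refer to \cite[Chapters 4, 7 and 9]{DDMS99}. The open normal subgroups $G_n=G^{p^n}$ are uniform for large $n$. The image of $\log\colon G\to\fg$ is a lattice, and $\ad(\log g)$ is divisible by $p$ (by $4$ if $p=2$) as an endomorphism of it. Hence a subspace of $\fg$ is an ideal if and only if it is stable under some open subgroup, and then it is stable under $G$. For an ideal $\fh$, the set $G(\fh)=\log^{-1}(\fh)$ is a closed normal subgroup with Lie algebra $\fh$. If $G$ is uniform, then so are $G(\fh)$ and $G/G(\fh)$, and both $\OO G$ and its reduction are domains. For a closed subgroup $N$, the ring $\OO N$ is compact and Noetherian, so its one-sided ideals are closed, and the $\OO N$-module $\OO G$ is a direct product of copies of $\OO N$, one of which is $\OO N\cdot 1$.

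The first lemma is a version of Ardakov's controller theorem \cite{Ard12a}.

\begin{lem}\label{lem:controller}
Let $H$ be a compact $p$-adic Lie group and $I$ an ideal of $KH$. Any intersection of closed normal subgroups controlling $I$ controls $I$.
\end{lem}
\begin{proof}
A closed normal subgroup is the intersection of the open normal subgroups containing it, so we need only consider open ones. An open subgroup $U$ controls $I$ exactly when $I$ is stable under the projection $KH\to KU$ which kills the other cosets. This settles finite intersections. Now let $U_1\supseteq U_2\supseteq\cdots$ control $I$, and put $N=\bigcap U_j$ and $I^\circ=I\cap\OO H$. The compact sets $I^\circ\cap\OO U_j$ decrease to $I^\circ\cap \OO N$. So for each open ideal $\mathfrak o$ and large $j$ we have
\[
I^\circ=(I^\circ\cap\OO U_j)\OO H\subseteq (I^\circ\cap\OO N)\OO H+\mathfrak o .
\]
Since right ideals are closed, $N$ controls $I$.
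\end{proof}

\begin{defi}
The \emph{controller} of an ideal is the smallest closed normal subgroup controlling it.
\end{defi}

\begin{cor}\label{cor:test}
If a proper ideal $I$ of $KG$ is controlled by $Z(G)$, then $I\cap KH=0$ for every closed subgroup $H$ with $H\cap Z(G)=1$.
\end{cor}
\begin{proof}
The ideal $I\cap KH$ is controlled by the groups $H\cap Z(G)G_n$, whose intersection is trivial.
\end{proof}

Next we see that resonance does not occur for algebraic groups. The hypothesis below holds for nilpotent Lie algebras and, by the Jordan decomposition, for Lie algebras of linear algebraic groups. It passes to quotients.

\begin{lem}\label{lem:algebraic}
If $\fg$ is spanned by $\ad$-semisimple and $\ad$-nilpotent elements, then $\fg$ is not resonant.
\end{lem}
\begin{proof}
Let $\fm$ and $X$ be as in the definition. Their common centralizer contains $[\fg,\fg]$, so by Schur's lemma $\fg$ acts on $\fm$ through a field. Hence $\ad$-nilpotent elements centralize $\fm$. Since $(\ad Y)^2X=0$ for all $Y$, the $\ad$-semisimple elements centralize $X$. Thus $\fm$ is central, a contradiction.
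\end{proof}

\begin{prop}\label{prop:examples}
Let $G$ be uniform. If $\fg$ has a simple ideal or is resonant, then $KG$ has a faithful prime which is not controlled by $Z(G)$.
\end{prop}
\begin{proof}
We write $K'$ for a sufficiently large finite extension of $K$, with integers $\OO'$ and residue field $k'$.

Let $\fs$ be a simple ideal, $S=G(\fs)$, and $V$ an absolutely simple ideal of $\fs\otimes K'$. Let $P$ be the kernel of the map $KG\to\End(V)\otimes K'(G/S)$ given by $g\mapsto\Ad(g)\otimes gS$. By Burnside's theorem applied to $S$, the image spans the target over $K'$. The target is a prime ring, so $P$ is prime. The group $P^\dagger$ lies in $S$ and has zero Lie algebra, so it is trivial. Finally $P\cap KS\neq0$, and Corollary \ref{cor:test} applies.

Now let $\fm$ and $X$ exhibit a resonance. As $\fg$ acts on $\fm$ through a field, there are $\QQ_p$-linear maps $\lambda\colon\fg\to K'$ and $\iota\colon\fm\hookrightarrow K'$ with $\iota([Y,m])=\lambda(Y)\iota(m)$, and $\ker\lambda$ is the centralizer of $X$. Put $\fc=[\fg,X]$. Then $\fm\oplus\QQ_pX\oplus\fc$ is an abelian ideal; let $A$ be the corresponding normal subgroup, and write the elements of $\log A$ as $m+sX+c$. Rescale $X$ and $\iota$ so that $s$ ranges over $\ZZ_p$ and $\iota(m)\in p^2\OO'$. The formula $\theta([Y,X])=e^{\lambda(Y)}$ defines an injective character of the lattice $[\log G,X]$ in $\fc$. Extend it to a character, with values congruent to $1$ in $\OO'$, of a larger lattice containing all the components $c$. Define $\psi\colon\OO'A\to\OO'[[z-1]]$ by
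\[
\psi(\exp(m+sX+c))=\exp(\iota(m)z)\,\theta(c)\,z^s .
\]
This map is onto, since its reduction is. For $Y\in\log G$ it intertwines conjugation by $\exp Y$ with the substitution $z\mapsto e^{\lambda(Y)}z$. Hence $\ker\psi$ is $G$-stable, and we may form the ring $\Lambda=\OO'G/(\ker\psi)\OO'G$. As an $\OO'A$-module it is a product of copies of $\OO'[[z-1]]$, so it is $p$-torsion free and $p$-adically separated. Its reduction is the domain $k'[[G/G(\fm\oplus\fc)]]$. Thus $\Lambda$ is a domain, and the kernel $P$ of $KG\to\Lambda[1/p]$ is prime. The reduction shows that $P^\dagger\subseteq G(\fm\oplus\fc)$, and $\psi$ is injective on this group, so $P$ is faithful.

Let $H\cong\ZZ_p^2$ be generated by a non-trivial element of $G(\fm)$ and by $\exp(p^jX)$ for some large $j$. Then $H\cap Z(G)=1$. The two-dimensional ring $\OO'[[z-1]]$ is finite over the image of the three-dimensional ring $\OO H$, so $P\cap KH\neq0$, and Corollary \ref{cor:test} applies again.
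\end{proof}

\section{Quantized ranks and central projections}

In this section and the next, $P$ is a faithful prime of $KG$. We put $R=KG/P$, let $D$ be the controller of $P$ and $\fd$ its Lie algebra, and set $D_n=D\cap G_n$. The image of $KN$ in $R$ is denoted $R_N$.

\subsection{Goldie's theorem}

By Goldie's theorem \cite[Chapter 2]{MR01}, a semiprime Noetherian ring has a semisimple Artinian ring of fractions, in which every element that is regular on one side is invertible. The ring of fractions $Q$ of $R$ is simple. Ranks in $Q$ are therefore quantized, in the sense that the normalized rank takes only finitely many values. In particular, a family of commuting idempotents in $Q$ is finite, and the ranks of the powers of an element stabilize.

\begin{lem}\label{lem:goldie}
Let $N\trianglelefteq G$ be closed. Then $R_N$ is semiprime, and its ring of fractions $Q_N$ is a subring of $Q$. The group $G$ permutes the minimal central idempotents of $Q_N$ transitively.
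\end{lem}
\begin{proof}
A right ideal of $R$ which is stable under left multiplication by $G$ is two-sided, because ideals of $\OO G$ are closed. So $IR=RI$ for every $G$-stable ideal $I$ of $R_N$, and two non-zero such ideals have a non-zero product. This gives semiprimeness and transitivity. By the Ore condition, the elements of $R$ killed on the left by some regular element of $R_N$ form a right ideal. It is stable under left multiplication by $G$, hence two-sided. Being finitely generated, it is killed by a single regular element, so it is zero. Thus regular elements of $R_N$ are invertible in $Q$.
\end{proof}

We will need a norm on $Q$, as in \cite{Ard12b,Jon19}, and use two results of Schneider and Teitelbaum.
\begin{itemize}
\item[(ST1)] Over a Noetherian Banach algebra, finitely generated modules have a unique Banach module topology, their submodules are closed, and module maps between them are bounded with closed range \cite[Proposition 2.1]{ST03}.
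\item[(ST2)] There are Noetherian Banach $K$-algebras $\mathcal D_r$, with continuous homomorphisms $\OO G\to\mathcal D_r$, which are flat over $KG$ and such that every non-zero finitely generated $KG$-module has a non-zero base change to some $\mathcal D_r$ \cite[\S3 and Theorems 5.1, 5.2]{ST03}.
\end{itemize}

\begin{lem}\label{lem:banach}
The algebra $Q$ embeds in a Banach $K$-algebra $B$ such that $\OO G\to B$ is continuous.
\end{lem}
\begin{proof}
Choose $r$ with $M=R\otimes_{KG}\mathcal D_r\neq0$. By flatness, a regular $c\in R$ acts injectively on $M$ from the left, so it is bounded below by (ST1). If $q\in Q$ and $qc\in R$, then $cm\mapsto (qc)m$ is a bounded map $cM\to M$. Let $\|q\|$ be the infimum of the norms of these maps over all such $c$. By the Ore condition the subspaces $cM$ are directed downwards, and given $q$ and $c$ there is a regular $c'$ with $qc'\in cR$. Hence $\|\cdot\|$ is an ultrametric, submultiplicative $K$-seminorm with $\|1\|=1$. It is a norm since $Q$ is simple, and on $R$ it is dominated by the norm of $\mathcal D_r$. Let $B$ be the completion.
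\end{proof}

Fix $n_0$ such that $G_{n_0}$ is uniform and $\|g-1\|\leq|p|^2$ on $G_{n_0}$. The logarithm series then gives an injective, $G$-equivariant Lie homomorphism $\fg\to B$, and we regard $\fg$ as a subspace of $B$. An element of $B$ which commutes with some open subgroup commutes with $\fg$, hence with $G_{n_0}$ and with $Q_{G_{n_0}}$. We write $\Qfc$ for the subring of $Q$ formed by such elements. It plays the role of the FC-centre. Recall that $b$ is \emph{quasi-nilpotent} if $\|b^k\|^{1/k}\to0$.

\begin{lem}\label{lem:quasi}
An abelian ideal $\fb$ of $\fg$ contains no non-zero quasi-nilpotent element.
\end{lem}
\begin{proof}
The quasi-nilpotent elements of $\fb$ form a $G$-stable subspace $\fh$. Let $H=G(\fh)\cap G_{n_0}$ and $h\in H$. Then $y=h-1\in Q$ is quasi-nilpotent. As ranks are quantized, $y^k=y^{k+1}q$ for some $k$ and some $q\in Q$, so $y^k=y^{k+l}q^l\to0$ as $l\to\infty$. Thus $y$ is nilpotent. But $R_H$ is commutative and semiprime, so $y=0$, and $H=1$ by faithfulness.
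\end{proof}

\subsection{Central projections}

The next proposition is the counterpart of \cite[Proposition 3.3]{AK19}, where central projections are located by means of their Fourier coefficients. The link between ideals of crossed products and inner automorphisms of rings of fractions is classical; see \cite[Chapters 3 and 4]{Pas89}.

\begin{prop}\label{prop:fourier}
There is an open subgroup $D'$ of $D$ such that, for every $g\in D'$ and every $n$, we can write $g=uz$ with $u\in Q_{D_n}^\times$ and $z\in \Qfc$.
\end{prop}
\begin{proof}
Write $Q_n=Q_{D_n}$; these rings decrease with $n$. For $n\geq n_0$ the idempotents of $Q_n\cap\Qfc$ are central in $Q_n$, so they form a finite Boolean algebra. It is independent of $n$ for large $n$, and we consider only such $n$. By Lemma \ref{lem:goldie}, $G$ permutes its atoms $\eps_1,\dots,\eps_m$ transitively. Put
\[
N_{n,i}=\{g\in D\mid g\eps_i=\eps_ig \text{ and } vg\in\Qfc \text{ for some unit $v$ of } \eps_iQ_n\}.
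\]
This set contains $D_n$ and is closed under products, so it is an open subgroup of $D$. It decreases with $n$. We claim that $N_{n,1},\dots,N_{n,m}$ generate $D$.

The crossed product $\Sigma=Q_n\otimes_{KD_n}KD=Q_n*(D/D_n)$ is semisimple by Maschke's theorem \cite[\S4]{Pas89}. So the kernel of the multiplication map $\Sigma\to Q$ is $(1-e)\Sigma$ for a central projection $e$, which is fixed under conjugation by $G$. Expand $e=\sum_{c\in D/D_n}e_c$ along the cosets, and let $N\trianglelefteq G$ be generated by $D_n$ and the cosets $c$ with $e_c\neq0$. Then $(1-e)\Sigma$ is graded by $D/N$. Its preimage in $KD$ is $P\cap KD$, which is therefore controlled by $N$. Hence $N$ controls $P$, and $N=D$.

It remains to place each coset with $e_c\neq0$ in some $N_{n,i}$. Write $e_c=v_0g$ with $g\in c$ and $v_0\in Q_n$, and choose $i$ with $v=\eps_iv_0\neq0$. The group $G_n$ acts trivially on $D/D_n$, so it fixes $e_c$. Hence the element $vg$ of $Q$ lies in $\Qfc$ and commutes with $Q_n$. It follows that $Q_nv=vQ_n$, so $v$ is a unit of $\eps Q_n$ for a central idempotent $\eps\leq\eps_i$. Both $Q_ng$ and $\eps Q_ng=Q_nvg$ are stable under conjugation by $G_n$, so $G_n$ fixes $\eps$, and $\eps=\eps_i$. Since $vg$ commutes with $\eps_i$, we get $g\eps_ig^{-1}\geq\eps_i$, and equality holds as both are atoms. Thus $g\in N_{n,i}$, proving the claim.

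Put $N_i=\bigcap_nN_{n,i}$. By compactness, for each $k$ we have $N_{n,i}\subseteq N_iD_k$ for large $n$, so the $N_i$ generate $D$ topologically. They are permuted transitively by $G$, and each is normalized by an open subgroup. Their Lie algebras are therefore ideals, and all equal one ideal $\fh$. Then $D\subseteq G(\fh)$, so $D'=\bigcap_iN_i$ is open in $D$. For $g\in D'$, the sum $v$ of the units given by the $N_{n,i}$ is a unit of $Q_n$ with $vg\in\Qfc$.
\end{proof}

\subsection{The controller is reductive}

Let $K'$ be a finite extension of $K$ with integers $\OO'$, and put $B'=B\otimes_KK'$ and $\fd'=\fd\otimes_{\QQ_p}K'$. An $\OO'$-lattice $L\subset\fd'$ is \emph{small} if $[L,L]\subseteq pL$ and $L$ maps into the unit ball of $B'$. Every lattice has a small multiple. For small $L$, the $p$-adically completed enveloping algebra $\widehat{U(L)}$ has a polynomial ring as its reduction, so it is Noetherian. Let $U_L\subseteq B'$ be the image of $\widehat{U(L)}[1/p]$. With the quotient norm it is a Noetherian Banach algebra.

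\begin{prop}\label{prop:estimate}
Let $g\in D'$, and let $Y\in\fg\otimes K'$ be $\ad$-nilpotent. If $W=g^{-1}Yg-Y\in\fd'$ commutes with $Y$, then $W$ is quasi-nilpotent in $U_L$ for every small $L$, and hence in $B'$.
\end{prop}
\begin{proof}
Let $\delta=[Y,\cdot\,]$ act on $B'$, and fix $j$. As $\ad Y$ is nilpotent, there is a small lattice $L'\subseteq L$ with $[Y,L']\subseteq p^jL'$. Then $\delta$ has norm at most $|p|^j$ on $U=U_{L'}$. The inclusion $U\to U_L$ is contractive and $j$ is arbitrary, so it suffices to show that $\|W^k\|_U=O(|p|^{jk})$.

Choose $n\geq n_0$ with $\log D_n\subseteq p^2L'$, so that $R_{D_n}\subseteq U$. Write $g=uz$ as in Proposition \ref{prop:fourier}, and $u=a^{-1}b$ with $a,b\in R_{D_n}$ invertible in $B$. Since $z$ commutes with $\fg$, we have $\delta^k(u)=uW^k$. The left ideal $J=\{c\in U\mid cu\in U\}$ contains $a$, and it is $\delta$-stable because $\delta(c)u=\delta(cu)-cuW$. By (ST1), the map $J\to U$, $c\mapsto cu$, is bounded. The Leibniz rule gives
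\[
bW^k=a\,\delta^k(u)=\sum_{i=0}^k(-1)^i\binom ki\,\delta^{k-i}\big(\delta^i(a)\,u\big),
\]
so $\|bW^k\|_U=O(|p|^{jk})$. Left multiplication by $b$ is injective on $U$, hence bounded below by (ST1), and the estimate follows.
\end{proof}

\begin{thm}\label{thm:reductive}
We have $\fd=\fs\oplus\fa$ for ideals $\fs$ and $\fa$ of $\fg$, where $\fs$ is semisimple, $\fa$ is abelian, and $R_{G(\fs)}$ is finite dimensional.
\end{thm}
\begin{proof}
Let $\fb$ be an abelian ideal of $\fg$, and let $Y\in\fb$ and $g\in D'$. Then $g^{-1}Yg-Y\in\fb$ is quasi-nilpotent by Proposition \ref{prop:estimate}, and vanishes by Lemma \ref{lem:quasi}. So $\fd$ centralizes every abelian ideal of $\fg$.

Suppose that the solvable radical $\fa$ of $\fd$ is not abelian, and let $\fh$ be the last non-abelian term of its derived series. Then $[\fh,\fh]$ is an abelian ideal of $\fg$, so it is central in $\fd$. Choose $X,Y\in\fh$ with $[X,Y]\neq0$ and $g=\exp X\in D'$. Then $Y$ is $\ad$-nilpotent and $g^{-1}Yg-Y=-[X,Y]$ commutes with $Y$. The same two results give $[X,Y]=0$, a contradiction. So $\fa$ is abelian, hence central in $\fd$, and $\fd=\fs\oplus\fa$ with $\fs=[\fd,\fd]$ semisimple.

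Let $K'$ split a Cartan subalgebra of $\fs$. The $G$-conjugates of its root vectors span an ideal, hence all of $\fs\otimes K'$. Choose a basis $E_1,\dots,E_l$ among them. For each $E=E_i$ there is an $X\in\fs$ with $g=\exp X\in D'$ and $[X,E]=\alpha E$, where $\alpha\neq0$. As $g^{-1}Eg-E=(e^{-\alpha}-1)E$, Proposition \ref{prop:estimate} shows that $E$ is quasi-nilpotent in every $U_L$.

After rescaling, the $E_i$ and a basis of $\fa$ span a small lattice $L$. The reduction of the unit ball of $U_L$ is commutative, and the $E_i$ are nilpotent in it. By successive approximation, $U_L$ is a finite module over the central subalgebra $T$ which is the image of the Tate algebra on the basis of $\fa$. So $E^k=\sum_{j<k}t_jE^j$ for some $k$ and some $t_j\in T$. Applying $\prod_{j<k}(\ad X-j\alpha)$ gives $E^k=0$. By the Poincar\'e--Birkhoff--Witt theorem, $\fs$ generates a finite dimensional subalgebra of $B$. This subalgebra contains an open subgroup of $G(\fs)$, and the last assertion follows.
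\end{proof}

\section{Resonance and control by the centre}

It remains to decide when $\fa$ is central. We first pass to a commutative field. Choose $n_1\geq n_0$ so large that $S=G(\fs)\cap G_{n_1}$ and $A=G(\fa)\cap G_{n_1}$ lie in $D'$. These are commuting normal subgroups of $G$, and $A$ is a free $\ZZ_p$-module. Put $A_n=A^{p^n}$.

\begin{lem}\label{lem:field}
There are a finite extension $K'$ of $K$, an open subgroup $\Gamma$ of $G$ and a $\Gamma$-stable prime ideal $\mathfrak p$ of $K'A$ with the following properties. Let $F=\Frac(K'A/\mathfrak p)$, and let $F_n$ be the subfield generated by the image of $K'A_n$. Then $A$ embeds in $F^\times$, and every element of $A$ is, for every $n$, a product of an element of $F_n$ and an element of $F^\Gamma$.
\end{lem}
\begin{proof}
The algebra $R_S$ is finite dimensional, semisimple and generated by $\fs$. Its centre $K_S$ commutes with $\fg$, because $\fs$ is a direct factor of $\fg$. Put $C_n=K_SR_{A_n}$. As $R_S$ is an Azumaya algebra over $K_S$, we have $R_{SA_n}=R_S\otimes_{K_S}C_n$. So the centre of $Q_{SA_n}$ is the total ring of fractions $\Frac C_n$.

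Given $g\in A$ and $n$, choose $k$ with $D_k\subseteq SA_n$, and write $g=uz$ with $u\in Q_{D_k}^\times$ and $z\in\Qfc$. Both $g$ and $z$ commute with $SA$, hence so does $u$. Thus $u\in\Frac C_n$ and $z\in\Frac C_0$. Now let $\eps$ be a minimal central idempotent of $Q_{SA}$ and $\Gamma$ its stabilizer in $G_{n_0}$, and take $K'=\eps K_S$ and $K'A/\mathfrak p=\eps C_0$. This gives the factorization.

The kernel of $A\to F^\times$ is $\Gamma$-stable, so it has an open subgroup which is normal in $G$. This subgroup acts trivially on all conjugates of $\eps$, whose sum is $1$, so it is trivial. As $A$ is torsion free, the kernel is trivial.
\end{proof}

Let $C\subset F$ be the image of $\OO'A$. It is a complete local domain, so it is finite over a subring $\OO'[[T_1,\dots,T_e]]$. A \emph{point} is a $K'$-embedding $x$ of $F$ into a complete, algebraically closed valued extension $\Omega$ of $K'$ which is continuous on $C$. For example, give $\OO'[[T_1,\dots,T_e]]$ the Gauss norm of radius $\varrho\in(0,1)$, and let $\Omega_\varrho$ be a complete, algebraically closed extension of its field of fractions. Every embedding $F\to\Omega_\varrho$ over this subring is a point. A point defines an injective $\QQ_p$-linear map $dx\colon\fa\to\Omega$ by $dx(\log g)=\log x(g)$, and we extend $dx$ linearly to $\fa\otimes\Omega$.

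For $r$ a power of $p$, let $\TT_r$ be the Tate algebra of power series over $\Omega$, in one or several variables, which converge on the closed polydisc of radius $r$. It is integrally closed, and the constant term of a unit dominates its other terms. Hence:
\begin{itemize}
\item[$(*)$] If $\phi\in\Frac\TT_r$ and a positive power of $\phi$ is a unit of $\TT_r$, then $\phi$ is a unit of $\TT_r$, and its coefficients in degree $k$ have absolute value at most $|\phi(0)|r^{-k}$.
\end{itemize}

Fix a basis $Y_1,\dots,Y_l$ of $\fg$ and put $Y(t)=\sum t_iY_i$. For a point $x$, the formula
\begin{equation}\label{eq:flow}
x_t(g)=x(g)\exp\big(dx(e^{\ad Y(t)}X-X)\big),\qquad g=\exp X\in A,
\end{equation}
defines a continuous homomorphism $K'A\to\TT_r$ for small $r$. For $t$ near $0$ in $\ZZ_p^l$ it specializes to $x\circ\Ad(\exp Y(t))$, and a power series vanishing at all such $t$ is zero. So $x_t$ kills $\mathfrak p$ and extends to an embedding $x_t\colon F\to\Omega[[t]]$, which sends $F^\Gamma$ to constants.

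\begin{lem}\label{lem:flow}
Let $x$ be a point and $Y\in\fg\otimes\Omega$. If $e^{\tau\ad Y}$ converges on $\fa\otimes\Omega$ for $|\tau|\leq r$, then $|dx([Y,X])|\leq1/r$ for all $X\in\log A$.
\end{lem}
\begin{proof}
Restrict $x_t$ to the line $Y(t)=\tau Y$ to obtain $x_\tau\colon F\to\Omega[[\tau]]$. For large $n$ the exponents in \eqref{eq:flow} are small in $\TT_r$ for all $g\in A_n$, so $x_\tau(K'A_n)\subseteq\TT_r$. For $g\in A$, Lemma \ref{lem:field} now gives $x_\tau(g)\in\Frac\TT_r$, and $x_\tau(g)^{p^n}$ is a unit of $\TT_r$. Apply $(*)$ in degree one.
\end{proof}

In particular, $dx([Y,\fa])=0$ if $Y\in\fg\otimes\Omega$ acts nilpotently on $\fa\otimes\Omega$. By the theorems of Levi and Lie, the derived algebra of a linear Lie algebra over $\Omega$ is spanned by nilpotent endomorphisms. Since $dx$ is injective on $\fa$, it follows that $[\fg,\fg]$ centralizes $\fa$. So we have a Fitting decomposition
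\[
\fa=\fa^0\oplus\fa^1,
\]
where $\fg$ acts nilpotently on $\fa^0$ and $[\fg,\fa^1]=\fa^1$. The same reasoning shows that $\fa$ is central if $\fa^1=0$. Put $A^i=A\cap G(\fa^i)$, and let $F^0\subseteq F$ be the subfield generated by the image of $K'A^0$.

\begin{lem}\label{lem:finite}
For every $b\in A^1$, the element $b-1$ is nilpotent in $C/pC$. Moreover, $F$ is a finite extension of $F^0$.
\end{lem}
\begin{proof}
Lemma \ref{lem:flow} applies with $r=1$ to all $Y\in\log G$. Since $\fa^1\subseteq[\fg,\fa]$, the numbers $|\log x(b)|$ are bounded independently of the point $x$.

Let $y^s+c_1y^{s-1}+\dots+c_s=0$ be the minimal equation of $y=b-1$ over the field of fractions of the normal ring $\OO'[[T_1,\dots,T_e]]$. Its coefficients lie in this ring. Suppose that some $c_i$ has non-zero reduction. Then for all $\varrho$ close to $1$ the largest root in $\Omega_\varrho$ has absolute value $\max_i|c_i|^{1/i}=\varrho^\kappa$, with $\kappa$ independent of $\varrho$. This root is $x(y)$ for a point $x$, so $\kappa>0$. If $\varrho^\kappa\notin p^\QQ$, then the terms of the logarithm series have distinct absolute values, and
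\[
|\log x(b)|=\max_j \varrho^{\kappa j}/|j| .
\]
This tends to infinity as $\varrho\to1$, a contradiction. So all $c_i$ reduce to zero, and $y$ is nilpotent modulo $p$.

The group $A^0A^1$ is open in $A$. By the first part, the quotient of $C$ by $p$ and $A^0-1$ is therefore finite. By the topological Nakayama lemma, $C$ is finite over $\OO'A^0$.
\end{proof}

\begin{thm}\label{thm:resonance}
If $\fa$ is not central, then $\fg$ is resonant, and some central element of infinite order in $G$ is algebraic over $K$ in $R$.
\end{thm}
\begin{proof}
We have $\fa^1\neq0$. Choose a minimal ideal $\fm\subseteq\fa^1$, which is not central, and a point $x$. Since $\fg$ acts on $\fm$ through a field, $\fm\otimes\Omega$ is spanned by weight vectors. Choose one, $\xi$, with $dx(\xi)\neq0$. Its weight $\lambda\colon\fg\to\overline\QQ_p$ has the centralizer of $\fm$ as its kernel.

For $b\in A^1$ the series for $\log b$ converges in $C[1/p]$ by Lemma \ref{lem:finite}, and $x_t$ sends its sum to $dx(e^{\ad Y(t)}\log b)$. Taking linear combinations, we find that
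\[
\phi=e^{\lambda(Y(t))}=dx(\xi)^{-1}\,dx(e^{\ad Y(t)}\xi)
\]
lies in the field generated by $\Omega$ and $x_t(F)$. So $\phi$ has degree at most $[F:F^0]$ over the field generated by $\Omega$ and $x_t(F^0)$. Put $\nu=[F:F^0]!$.

Let $r\geq1$ be arbitrary. For $g\in A^0$ the exponent in \eqref{eq:flow} is a polynomial in $t$ of bounded degree. So for large $n$, the map $x_t$ sends $K'(A^0\cap A_n)$ into $\TT_r$, and $\phi^{p^n}\in\TT_r^\times$. Put $\mathcal K=\Frac\TT_r$. Then $x_t(F^0)$ lies in the finite extension $\mathcal K(x_t(A^0))$, over which $\phi$ has degree at most $[F:F^0]$. The field $\mathcal K$ contains all roots of unity, so by Kummer theory \cite[VI, \S8]{Lan02} we have $[\mathcal K(\Delta):\mathcal K]=[\Delta:\mathcal K^\times]$ for every multiplicative group $\Delta$ which contains $\mathcal K^\times$ with finite index. It follows that $\phi^\nu/x_t(g_r)\in\mathcal K$ for some $g_r=\exp X_r\in A^0$. By $(*)$, the non-constant coefficients of
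\[
\exp\big(\nu\lambda(Y(t))-dx(e^{\ad Y(t)}X_r-X_r)\big)
\]
have absolute value at most $1/r$. Let $r\to\infty$, and let $X\in\log A^0$ be a limit point of the $X_r$. Then $dx(e^{\ad Y(t)}X-X)=\nu\lambda(Y(t))$. In degrees one and two this reads
\[
dx([Y,X])=\nu\lambda(Y)\quad\text{and}\quad dx([Y,[Y,X]])=0\qquad\text{for all }Y\in\fg.
\]
Recall that $dx$ is injective on $\fa$. The first identity shows that $X$ and $\fm$ have the same centralizer. Since $\fg$ acts on $\fa$ by commuting operators, polarizing the second shows that $[\fg,X]$ is central. So $\fg$ is resonant.

Finally, choose a small $Y$ with $\lambda(Y)\neq0$. Then $h=\exp[Y,X]$ is central of infinite order, and $x(h)=e^{\nu\lambda(Y)}$ is a root of a non-zero polynomial $f$ over $K$. The central element $f(h)$ of the simple ring $Q$ is killed by the idempotent $\eps$ from the proof of Lemma \ref{lem:field}, so it is zero.
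\end{proof}

Theorem \ref{thm:A} follows by applying Theorems \ref{thm:reductive} and \ref{thm:resonance} and Lemma \ref{lem:algebraic} to $G/P^\dagger$. The next two corollaries make up Theorem \ref{thm:B}.

\begin{cor}\label{cor:centre}
Let $G$ be uniform. All faithful primes of $KG$ are controlled by $Z(G)$ if and only if $\fg$ has no simple ideal and is not resonant.
\end{cor}
\begin{proof}
The condition is necessary by Proposition \ref{prop:examples}. If it holds, then $\fs=0$ and $\fa$ is central, so $D\subseteq Z(G)$.
\end{proof}

\begin{cor}\label{cor:groupring}
Let $G$ be uniform. All non-zero ideals of $KG$ meet $K[G]$ non-trivially if and only if $\dim Z(G)\leq1$.
\end{cor}
\begin{proof}
Assume $\dim Z(G)\leq1$. As $KG$ is a Noetherian domain, every non-zero proper ideal contains a product of non-zero primes, and it suffices to treat a prime $P\neq0$. There is nothing to prove unless $P$ is faithful. If $\fs\neq0$, then the infinite group $G(\fs)$ is linearly dependent modulo $P$. If $\fa$ is not central, then Theorem \ref{thm:resonance} provides a non-zero element of $P\cap K[G]$. In the remaining case $Z(G)$ controls $P$, so $Z(G)\cong\ZZ_p$, and $P\cap KZ(G)$ contains a non-zero polynomial in a generator by the Weierstrass preparation theorem.

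Conversely, let $N\cong\ZZ_p^2$ be a closed central subgroup. Let $\mathfrak p\neq0$ be the kernel of the map $KN\to K[[z-1]]$ sending the two generators to $z$ and $w=\exp(p^2(z-1))$. The series $z^aw^b$ with $a,b\in\ZZ_p$ satisfy first order linear differential equations over $K(z)$, and solutions of such equations are linearly independent over $K(z)$ unless two of them have a rational ratio. Since $z^aw^b\in K(z)$ only for $a\in\ZZ$ and $b=0$, the series are linearly independent over $K$. So $\mathfrak p\cap K[N]=0$. Now suppose that $\sum_i\alpha_ig_i\in\mathfrak pKG$, with $\alpha_i\in K[N]$ and with the $g_i$ in distinct cosets of $N$. Projecting onto the cosets of $NG_n$ for large $n$ gives $\alpha_i\in\mathfrak pKG\cap KN=\mathfrak p$, so all $\alpha_i$ vanish. Thus $\mathfrak pKG\cap K[G]=0$.
\end{proof}

\end{document}
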